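# Absence of Self-Correcting Quantum Memory in Two-Dimensional Commuting Spin Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask whether a planar quantum spin system can hold a qubit passively while in contact with a heat bath. For every finite-range Hamiltonian with commuting terms we show that it cannot. We do not assume translation invariance, a stabilizer structure, frustration-freeness or local topological order, and the system may have phase transitions.

Chapter 2 fixes the setting, and Chapters 3 and 4 contain the results. In Chapter 3 we show that a slowly relaxing observable can be transported to either of two separated families of lines. It follows that all slow observables are close to one commutative algebra, with a constant independent of the volume.

In Chapter 4 we deduce that the thermal evolution approaches an entanglement-breaking channel. At every positive temperature, a thermally encoded qubit has a lifetime bounded independently of the system size. With an arbitrary encoder and decoder, the lifetime is at most linear in the number of spins. The method also gives a polynomial bound on bounded-degree planar graphs, and the bound $\exp O(L^{D-2})$ in dimension $D\ge3$.

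# Chapter 1. Introduction

A ferromagnet keeps a bit without any outside help, and keeps it longer the larger it is. A spin system that does the same for a qubit is called a *self-correcting quantum memory*; see [BLPSW] for a review. The four-dimensional toric code is one [DKLP, AHHH]. Balasubramanian, Davydova and Lin recently constructed one in three dimensions [BDL], and Yuan has given nearly optimal examples [Yua]. All these Hamiltonians have commuting terms.

In two dimensions self-correction has long been expected to be impossible. The existing theorems are of two kinds.

The first kind concerns energy barriers. Bravyi and Terhal proved that two-dimensional stabilizer codes have a bounded barrier [BT]. Haah and Preskill found string-like logical operators in commuting projector codes [HP]. Landon-Cardinal and Poulin, assuming local topological order, constructed a noise process that corrupts such a code at bounded energy cost [LP]. These results do not bound the lifetime under thermal noise, since the bath need not find the cheap paths. This loophole is known as *entropic protection* [LP, BAP].

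The second kind treats the thermal dynamics by proving a spectral gap. This was done for the toric code by Alicki, Fannes and Horodecki [AFH], and for stabilizer codes, in terms of a generalized barrier, by Temme [Tem]. Kómár, Landon-Cardinal and Temme treated abelian quantum doubles [KLT], and Lucia, Pérez-García and Pérez-Hernández treated Kitaev's models for all finite groups [LPP]. A separate obstruction, tied to the absence of local redundancies, appears in [YLPK].

To our knowledge, no bound excluding an exponential lifetime was known for general two-dimensional commuting Hamiltonians. A gap theorem cannot supply one, because the class contains the Ising ferromagnet. What is needed is a statement that permits slow classical information and forbids slow quantum information.

Our plan for such a statement resembles an argument in Cha's thesis on superselection sectors [Cha]. There, following [BDMRS], a charge is almost localized in a cone and *transportable* to any other cone. Charges are moved into well-separated regions, where their intertwiners commute up to a small error, and this asymptotic commutativity fixes the algebraic structure. The thesis concerns zero temperature and does not study lifetimes. We work with the almost conserved observables of a thermal system. We prove that they are transportable, and then move them apart. No theorem of [Cha] is used.

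## 1.1. Summary of Main Results

### 1.1.1. Slow observables are classical

Let $\rho$ be the Gibbs state and $\mathcal E$ the Dirichlet form of the Davies generator. Theorem 3.3.2 provides a commutative algebra $\mathcal Z$, commuting with the Hamiltonian, such that
$$\min_{Y\in\mathcal Z}\|X-Y\|_\rho^2\le t_*\,\mathcal E(X)\qquad\text{for all observables }X.$$
The time $t_*$ is explicit and does not depend on the volume. With $\mathcal Z=\mathbb C1$ this would be a spectral gap. As it stands, it says that the gap can fail only in classical directions.

The division of the plane into strips comes from [BT]. Inside a strip we combine the comparison argument of Holley and Stroock [HS] with Nachtergaele's martingale method [Nac]. A gap for isolated commuting chains is known [KB]. Our strips are coupled along their whole length to a quantum system that may be ordered or critical.

### 1.1.2. The lifetime of a qubit

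Suppose that a qubit can be decoded at time $t$ with entanglement fidelity at least $3/4$. Corollary 4.2.2 shows that $t\le23\,t_*$ for a thermal encoding, the type used in [AHHH, BDL]. For an arbitrary encoding into $n$ spins it gives $t=O(n\,t_*)$. The decoder is unrestricted. Thus exponential lifetimes are excluded for all encodings, and diverging lifetimes are excluded for thermal ones. By [BDL], both statements fail in three dimensions.

Two questions are left open. We do not treat non-commuting Hamiltonians, and we do not know whether the factor $n$ is needed for encodings far from equilibrium.

# Part 1. Preliminaries

# Chapter 2. Commuting spin systems in a heat bath

This chapter introduces the Hamiltonians and their thermal dynamics.

Let $\Lambda$ be a set of $n$ sites, each carrying a Hilbert space of dimension at most $q$. For $S\subset\Lambda$, let $\mathcal A_S$ be the algebra of observables supported in $S$. Put $\mathcal A=\mathcal A_\Lambda$ and $S^c=\Lambda\setminus S$. We write $\operatorname{tr}_S:\mathcal A\to\mathcal A_{S^c}$ for the normalized partial trace, and $\|\cdot\|_1,\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms.

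## 2.1. Dynamics

Throughout, the Hamiltonian has the form
$$H=\sum_Z h_Z,\qquad h_Z=h_Z^*\in\mathcal A_Z,\qquad[h_Z,h_{Z'}]=0,\qquad\sum_{Z\ni x}\|h_Z\|\le J\ \text{ for all }x.$$
A *term* is a set $Z$ with $h_Z\ne0$. For $S,T\subset\Lambda$ define
$$H_S=\sum_{Z\cap S\ne\emptyset}h_Z,\qquad J(S,T)=\sum_{Z\cap S\neq\emptyset,\ Z\cap T\neq\emptyset}\|h_Z\|.$$
We call $S$ and $T$ *separated* if they are disjoint and no term meets both. Because the terms commute, the Heisenberg dynamics satisfies
$$\tau_t(A):=e^{itH}Ae^{-itH}=e^{itH_S}Ae^{-itH_S}\qquad\text{for }A\in\mathcal A_S.\tag{2.1}$$

**Definition 2.1.1.** The system is *$D$-dimensional with density $\nu$* if there is a map $\pi=(\pi_1,\dots,\pi_D):\Lambda\to\mathbb Z^D$ such that every fibre has at most $\nu$ sites and $\pi(Z)$ has $\ell^\infty$-diameter at most $1$ for every term $Z$.

An interaction of range $r$ on any finite subset of $\mathbb Z^2$ is two-dimensional with $\nu=r^2$: take $\pi_i(x)=\lfloor x_i/r\rfloor$. On a torus of side $L$, first fold each coordinate by $x_i\mapsto\min(x_i,L-x_i)$, which gives $\nu=4r^2$.

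Fix $0<\beta<\infty$ and let $\rho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$. We make $\mathcal A$ a Hilbert space by
$$\langle X,Y\rangle_\rho=\operatorname{Tr}(\rho X^*Y),\qquad\|X\|_\rho=\|X\rho^{1/2}\|_2.$$

## 2.2. The heat bath

Each site $x$ couples to the bath through self-adjoint operators $A_{x,\alpha}\in\mathcal A_{\{x\}}$. Write
$$\tau_t(A_{x,\alpha})=\sum_\omega e^{i\omega t}A_{x,\alpha}(\omega).$$
Then $[H,A_{x,\alpha}(\omega)]=\omega A_{x,\alpha}(\omega)$ and $A_{x,\alpha}(-\omega)=A_{x,\alpha}(\omega)^*$. By (2.1), only frequencies $|\omega|\le2J$ occur. The Davies generator [Dav] is
$$\mathcal L(\sigma)=\sum_{x,\alpha,\omega}\gamma_{x,\alpha}(\omega)\Big(A_{x,\alpha}(\omega)\,\sigma\,A_{x,\alpha}(\omega)^*-\tfrac12\{A_{x,\alpha}(\omega)^*A_{x,\alpha}(\omega),\sigma\}\Big).$$

**Assumption 2.2.1.** There are constants $\gamma_*,\kappa>0$ with the following properties.

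1. For $|\omega|\le2J$ we have $\gamma_{x,\alpha}(-\omega)=e^{\beta\omega}\gamma_{x,\alpha}(\omega)$ and $\gamma_{x,\alpha}(\omega)\ge\gamma_*$.
2. For all $x$ and all $X\in\mathcal A_{\{x\}}$,
$$\|X-\operatorname{tr}_xX\|_2^2\le\kappa\sum_\alpha\|[A_{x,\alpha},X]\|_2^2.\tag{2.2}$$

A finite $\kappa$ exists exactly when the couplings generate each one-site algebra. For qubits coupled through $\sigma^1$ and $\sigma^3$ one has $\kappa=1/4$. Expanding in an orthonormal operator basis of the other sites extends (2.2) to all $X\in\mathcal A$.

We use the quadratic forms
$$\mathcal D_x(X)=\sum_\alpha\|[A_{x,\alpha},X]\|_\rho^2,\qquad\mathcal D=\sum_x\mathcal D_x,$$
$$\mathcal E(X)=\frac12\sum_{x,\alpha,\omega}\gamma_{x,\alpha}(\omega)\,\|[A_{x,\alpha}(\omega),X]\|_\rho^2.$$
The last one is the Dirichlet form $-\langle X,\mathcal L^\dagger X\rangle_\rho$. An observable relaxes slowly when $\mathcal E(X)\ll\|X\|_\rho^2$.

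The *thermal evolution* is $\Phi_t=e^{t(\mathcal L+\mathcal L')}$, where $\mathcal L'$ is any Lindblad generator with $\mathcal L'(\rho)=0$. This allows for the free evolution, a Lamb shift commuting with $H$, and further baths at the same temperature.

# Part 2. Results

# Chapter 3. Transportability of slow observables

We show that an observable can be moved off a set of strips, at a cost controlled by its commutators with single spins. We then move it off two different sets of strips and compare the results.

## 3.1. Moving an observable off a region

Let $P_S$ be the orthogonal projection of $(\mathcal A,\langle\cdot,\cdot\rangle_\rho)$ onto $\mathcal A_{S^c}$, and put
$$V_S(X)=\|X-P_SX\|_\rho^2=\min_{Y\in\mathcal A_{S^c}}\|X-Y\|_\rho^2.$$
Note that $P_\emptyset=1$, and that $S\subset T$ implies $P_T\le P_S$. The map $P_S$ need not preserve positivity or adjoints.

**Definition 3.1.1.** Observables are *transportable to $\Gamma\subset\Lambda$ with constant $C$* if $V_{\Gamma^c}(X)\le C\,\mathcal D(X)$ for all $X\in\mathcal A$.

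**Lemma 3.1.2.** Let $S,T\subset\Lambda$ be disjoint.

1. If $S$ and $T$ are separated, then $P_SP_T=P_TP_S=P_{S\cup T}$ and $V_{S\cup T}\le V_S+V_T$.
2. In general, $V_{S\cup T}\le e^{2\beta J(S,T)}(V_S+V_T)$.
3. $V_S\le\kappa\,e^{2\beta J|S|}\sum_{x\in S}\mathcal D_x$.

*Proof.* (1) Put $w=e^{-\beta H_S}$, so that $\rho=w\rho_0$ with $\rho_0\in\mathcal A_{S^c}$ positive. We claim that
$$P_SX=\operatorname{tr}_S(Xw)\,\operatorname{tr}_S(w)^{-1}.$$
Call the right side $X'$. It belongs to $\mathcal A_{S^c}$ and satisfies $\operatorname{tr}_S((X-X')w)=0$. Hence $\operatorname{Tr}\big((X-X')w\rho_0Y^*\big)=0$ for all $Y\in\mathcal A_{S^c}$, which proves the claim.

If $S$ and $T$ are separated, then $w\in\mathcal A_{T^c}$. The formula then shows that $P_S$ maps $\mathcal A_{T^c}$ into $\mathcal A_{(S\cup T)^c}$. Therefore $P_SP_T=P_{S\cup T}P_SP_T=P_{S\cup T}$, and taking adjoints gives the other order. For commuting projections, $1-P_SP_T\le(1-P_S)+(1-P_T)$.

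(2) Let $H'$ be $H$ without the terms that meet both $S$ and $T$, and let $\rho'=e^{-\beta H'}/\operatorname{Tr}e^{-\beta H}$. Since all terms commute,
$$e^{-\beta J(S,T)}\rho'\le\rho\le e^{\beta J(S,T)}\rho'.$$
The squared norms $\operatorname{Tr}(X\rho X^*)$ and $\operatorname{Tr}(X\rho'X^*)$ obey the same inequalities, and so do squared distances to a fixed subspace. For $H'$ the sets $S$ and $T$ are separated. Pass to $\rho'$, apply (1), and pass back.

(3) With $\rho_0$ as in (1), we have $e^{-\beta J|S|}\rho_0\le\rho\le e^{\beta J|S|}\rho_0$. Put $Y=X\rho_0^{1/2}$. The maps $\operatorname{tr}_x$ are commuting orthogonal projections for the Hilbert–Schmidt product. By (2.2),
$$V_S(X)\le\|X-\operatorname{tr}_SX\|_\rho^2\le e^{\beta J|S|}\|Y-\operatorname{tr}_SY\|_2^2\le\kappa\,e^{\beta J|S|}\sum_{x\in S}\sum_\alpha\|[A_{x,\alpha},Y]\|_2^2.$$
For $x\in S$ we have $[A_{x,\alpha},Y]=[A_{x,\alpha},X]\rho_0^{1/2}$. Replacing $\rho_0$ by $\rho$ costs a second factor $e^{\beta J|S|}$. ∎

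## 3.2. Strips

**Definition 3.2.1.** Let $K\ge1$. Disjoint sets $S_1,\dots,S_m\subset\Lambda$ form a *$K$-chain* if $S_i$ and $S_j$ are separated whenever $|i-j|\ge2$, and $e^{2\beta J(S_j,S_{j+1})}\le K$ for all $j$.

Nothing is assumed about the coupling between the chain and the rest of $\Lambda$. For a set $I$ of indices we write $P_I,V_I$ for the objects belonging to $\bigcup_{i\in I}S_i$. An empty index set gives $P_I=1$. By Lemma 3.1.2(2), disjoint adjacent intervals $I,I'$ satisfy
$$V_{I\cup I'}\le K\,(V_I+V_{I'}).\tag{3.1}$$
Iterating (3.1) loses a power of $m$. The next lemma is what removes this loss.

**Lemma 3.2.2.** Let $S_1,\dots,S_m$ be a $K$-chain and $\theta=(1-1/K)^{1/2}$. For $1\le a\le b\le m$,
$$\big\|P_{[1,b-1]}P_{[a+1,m]}-P_{[1,m]}\big\|\le\theta^{\,b-a}.$$

*Proof.* Write $L_j=P_{[1,j-1]}$, $R_j=P_{[j+1,m]}$ and $P=P_{[1,m]}$. The projections $L_j$ decrease with $j$, the $R_j$ increase, and all of them dominate $P$.

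Let $j<m$, and suppose $R_jX=X$ and $PX=0$. Then (3.1), applied to $[1,j]$ and $[j+1,m]$, reads
$$\|X\|_\rho^2\le K\big(\|X\|_\rho^2-\|L_{j+1}X\|_\rho^2\big).$$
Since $L_{j+1}R_j-P=L_{j+1}(R_j-P)$, this gives $\|L_{j+1}R_j-P\|\le\theta$.

The claim is trivial for $b=a$. Let $a\le b<m$. By Lemma 3.1.2(1), $L_b$ and $R_b$ commute, so
$$L_{b+1}R_a=L_{b+1}L_bR_bR_a=(L_{b+1}R_b)(L_bR_a).$$
It follows that $L_{b+1}R_a-P=(L_{b+1}R_b-P)(L_bR_a-P)$. Induction on $b$ finishes the proof. ∎

**Proposition 3.2.3.** Let $S_1,\dots,S_m$ be a $K$-chain and $k=\lceil4+2\log_2K\rceil$. Then
$$V_{[1,m]}\le4\,(2K)^k\sum_{j=1}^mV_{\{j\}}.$$

*Proof.* Put $N=2^k$, so that $N\ge16K^2$. For $1\le j\le m$ define
$$I_j=[j-N+1,j]\cap[1,m],\qquad M_j=P_{[1,j-1]}-P_{[1,j]},\qquad F_j=P_{[1,j-N-1]}-P_{[1,j]}.$$
The $M_j$ are mutually orthogonal projections with sum $1-P_{[1,m]}$. Each $F_j$ is the sum of the $M_i$ with $\max(1,j-N)\le i\le j$. Hence
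$$\sum_j\|M_jX\|_\rho^2=V_{[1,m]}(X),\qquad\sum_j\|F_jX\|_\rho^2\le(N+1)\,V_{[1,m]}(X).$$

We have $M_jP_{I_j}=P_{[1,j-1]}P_{I_j}-P_{[1,j]}$. This vanishes for $j\le N$. For $j>N$ its norm is at most $\theta^N$, by Lemma 3.2.2 applied to $S_1,\dots,S_j$ with $a=j-N$ and $b=j$.

The projection $P_{I_j}$ commutes with $P_{[1,j]}$ by inclusion, and with $P_{[1,j-N-1]}$ by separation. So it commutes with $F_j$. Since $M_j=M_jF_j$, we obtain
$$M_jX=M_j(1-P_{I_j})X+M_jP_{I_j}F_jX,$$
and thus
$$\|M_jX\|_\rho\le V_{I_j}(X)^{1/2}+\theta^N\|F_jX\|_\rho.$$
Minkowski's inequality now gives
$$V_{[1,m]}^{1/2}\le\Big(\sum_jV_{I_j}\Big)^{1/2}+\theta^N\sqrt{N+1}\;V_{[1,m]}^{1/2}.$$
By the choice of $N$,
$$\theta^{2N}\le e^{-N/K}\le\frac{2K^2}{N^2}\le\frac1{8N},$$
so $\theta^N\sqrt{N+1}\le1/2$. Therefore $V_{[1,m]}\le4\sum_jV_{I_j}$.

At most $k$ rounds of bisection with (3.1) give $V_{I_j}\le K^k\sum_{i\in I_j}V_{\{i\}}$. Each index $i$ lies in at most $2^k$ of the intervals $I_j$, and the result follows. ∎

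**Corollary 3.2.4.** Let the system be two-dimensional with density $\nu$. Put $K=e^{6\nu\beta J}$ and $k=\lceil4+2\log_2K\rceil$. For each $c\in\mathbb Z$, observables are transportable to
$$\Gamma_c=\{x\in\Lambda:\pi_1(x)\equiv c\bmod4\}$$
with constant $C=4\kappa K(2K)^k$.

*Proof.* The complement of $\Gamma_c$ is the union of the strips
$$\Sigma_i=\{x:\pi_1(x)-c-4i\in\{1,2,3\}\},\qquad i\in\mathbb Z.$$
Distinct strips are separated, so $V_{\Lambda\setminus\Gamma_c}\le\sum_iV_{\Sigma_i}$ by Lemma 3.1.2(1).

Divide a strip into the sets $S_j=\{x\in\Sigma_i:\pi_2(x)=j\}$. Each has at most $3\nu$ sites, so $J(S_j,S_{j+1})\le3\nu J$ and they form a $K$-chain. Lemma 3.1.2(3) gives $V_{S_j}\le\kappa K\sum_{x\in S_j}\mathcal D_x$. Apply Proposition 3.2.3 and sum over the strips. ∎

## 3.3. Commutativity

We say that the system is *classical beyond time $t_*$* if there are nonzero, mutually orthogonal projections $p_1,\dots,p_s\in\mathcal A$ that sum to $1$ and commute with $H$, and whose linear span $\mathcal Z$ satisfies
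$$\min_{Y\in\mathcal Z}\|X-Y\|_\rho^2\le t_*\,\mathcal E(X)\qquad\text{for all }X\in\mathcal A.\tag{3.2}$$

**Proposition 3.3.1.** Suppose that observables are transportable, with constant $C$, to each of two separated sets $\Gamma_1,\Gamma_2$. Then the system is classical beyond time $4C/\gamma_*$.

*Proof.* For $i=1,2$, let $\mathcal N_i$ be the unital $*$-algebra generated by the algebras $\tau_t(\mathcal A_{\Gamma_i})$, $t\in\mathbb R$. By (2.1), $\tau_t(\mathcal A_{\Gamma_1})$ is supported outside $\Gamma_2$. For $A\in\mathcal A_{\Gamma_1}$ and $B\in\mathcal A_{\Gamma_2}$ we therefore have
$$[\tau_t(A),\tau_u(B)]=\tau_u([\tau_{t-u}(A),B])=0.$$
So $\mathcal N_1$ and $\mathcal N_2$ commute.

Let $E_i$ be the orthogonal projection onto $\mathcal N_i$. It is an $\mathcal N_i$-bimodule map. This is a case of Takesaki's theorem [Tak], and it can be checked directly. Let $A\in\mathcal N_i$. The adjoint of $X\mapsto AX$ is $X\mapsto A^*X$, and the adjoint of $X\mapsto XA$ is $X\mapsto X\rho A^*\rho^{-1}$. Here $\rho A^*\rho^{-1}\in\mathcal N_i$, by analytic continuation of $t\mapsto\tau_t(A^*)$. All four maps preserve $\mathcal N_i$, so they commute with $E_i$.

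Let $\mathcal Z$ be the centre of $\mathcal N_1$. The automorphisms $\tau_t$ permute its finitely many minimal projections, and by continuity they fix each one. These projections thus commute with $H$.

For $A\in\mathcal N_1$ and $B\in\mathcal N_2$ we have $[A,E_1B]=E_1[A,B]=0$. Hence $E_1E_2X\in\mathcal Z$ for every $X$. Since $\mathcal A_{\Gamma_i}\subset\mathcal N_i$,
$$\|X-E_1E_2X\|_\rho^2=\|X-E_1X\|_\rho^2+\|E_1(X-E_2X)\|_\rho^2\le V_{\Gamma_1^c}(X)+V_{\Gamma_2^c}(X)\le2C\,\mathcal D(X).$$

Each $\tau_t$ is an isometry for $\|\cdot\|_\rho$ and fixes $\mathcal Z$ pointwise. Applying the last inequality to $\tau_{-t}(X)$ gives, for all $t$,
$$\min_{Y\in\mathcal Z}\|X-Y\|_\rho^2\le2C\sum_{x,\alpha}\Big\|\sum_\omega e^{i\omega t}[A_{x,\alpha}(\omega),X]\Big\|_\rho^2.$$
In the long-time average the terms with different frequencies drop out. What remains is at most $(4C/\gamma_*)\,\mathcal E(X)$. ∎

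**Theorem 3.3.2.** Every two-dimensional commuting spin system with density $\nu$ that satisfies Assumption 2.2.1 is classical beyond time
$$t_*=\frac\kappa{\gamma_*}\,(2K)^{9+2\log_2K},\qquad K=e^{6\nu\beta J}.$$

*Proof.* The two sets of Corollary 3.2.4 with $c=0$ and $c=2$ are separated. Proposition 3.3.1 gives the time $16\kappa K(2K)^k/\gamma_*$. Now use $16K\le(2K)^4$ and $k\le5+2\log_2K$. ∎

The theorem rules out any pair of long-lived logical Pauli operators, however they are dressed by a decoder.

**Corollary 3.3.3.** If (3.2) holds, then all self-adjoint $X,Y\in\mathcal A$ satisfy
$$\big\|\rho^{1/2}[X,Y]\rho^{1/2}\big\|_1\le2\sqrt{t_*}\,\Big(\mathcal E(X)^{1/2}\|Y\|_\rho+\|X\|_\rho\,\mathcal E(Y)^{1/2}\Big).$$

*Proof.* Put $\rho_l=p_l\rho/\operatorname{Tr}(p_l\rho)$. The orthogonal projection of $X$ onto $\mathcal Z$ is $X'=\sum_l\operatorname{Tr}(\rho_lX)\,p_l$, which is self-adjoint. Define $Y'$ in the same way. Since $[X',Y']=0$,
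$$[X,Y]=[X-X',Y]+[X',Y-Y'].$$
Apply $\|\rho^{1/2}AB\rho^{1/2}\|_1\le\|A^*\|_\rho\|B\|_\rho$ to each of the four products, and use (3.2). ∎

# Chapter 4. On the lifetime of quantum information

We now pass from observables to states. Sections 4.1 and 4.2 use only (3.2). By Theorem 3.3.2, they apply to every two-dimensional commuting system, with $t_*$ independent of $n$. The last section treats other geometries.

Let $R$ be a finite-dimensional reference system. Operators and channels of the spin system act trivially on $R$, and we keep the same symbols for them. Logarithms without a subscript are natural.

## 4.1. Entropy production

With $\rho_l=p_l\rho/\operatorname{Tr}(p_l\rho)$ as above, define the channel
$$\mathcal M(\sigma)=\sum_l\operatorname{Tr}_\Lambda(p_l\sigma p_l)\otimes\rho_l.$$
It measures the label $l$ and prepares the state $\rho_l$, so it is entanglement breaking. For a full-rank state $\sigma$ on $R\Lambda$, the entropy production [Spo] is
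$$\operatorname{EP}(\sigma)=-\operatorname{Tr}\big[\mathcal L(\sigma)(\log\sigma-\log\rho)\big].$$

**Lemma 4.1.1.** If (3.2) holds, then every full-rank state $\sigma$ on $R\Lambda$ satisfies
$$\|\sigma-\mathcal M(\sigma)\|_1^2\le4\,t_*\operatorname{EP}(\sigma).$$

*Proof.* For an operator $X$ on $R\Lambda$, define $\|X\|_\rho=\|X\rho^{1/2}\|_2$ and $\mathcal E(X)$ by the same formulas as before. Both $\|X\|_\rho^2$ and $\mathcal E(X)$ are sums over the matrix entries of $X$ in an orthonormal basis of $R$. So (3.2) holds with $\mathcal B(\mathcal H_R)\otimes\mathcal Z$ in place of $\mathcal Z$.

We first show that $X=\sigma^{1/2}\rho^{-1/2}$ satisfies
$$\operatorname{EP}(\sigma)\ge4\,\mathcal E(X).\tag{4.1}$$
This is a standard property of Davies generators [KT]; we give the computation. Let $\sigma=\sum_a\lambda_a|a\rangle\langle a|$, and suppress the indices $x,\alpha$. Using $[H,A(\omega)]=\omega A(\omega)$ for the term with $\log\rho$, we find
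$$\operatorname{EP}(\sigma)=\sum_{\omega,a,b}\gamma(\omega)\,|A(\omega)_{ab}|^2\,\lambda_b\log\frac{\lambda_b}{e^{\beta\omega}\lambda_a}.$$
Symmetrize under $(\omega,a,b)\mapsto(-\omega,b,a)$, using Assumption 2.2.1(1). Then apply $(u-v)\log(u/v)\ge4(\sqrt u-\sqrt v)^2$ with $u=\lambda_b$ and $v=e^{\beta\omega}\lambda_a$. This gives
$$\operatorname{EP}(\sigma)\ge2\sum_\omega\gamma(\omega)\,\big\|A(\omega)\sigma^{1/2}-e^{\beta\omega/2}\sigma^{1/2}A(\omega)\big\|_2^2.$$
Since $\rho^{-1/2}A(\omega)\rho^{1/2}=e^{\beta\omega/2}A(\omega)$, the operator inside the norm is $[A(\omega),X]\rho^{1/2}$. This proves (4.1).

Let $Y=\sum_lY_l\otimes p_l$ be the orthogonal projection of $X$ onto $\mathcal B(\mathcal H_R)\otimes\mathcal Z$, and put $\varphi=Y\rho^{1/2}$. Then $\|\varphi\|_2\le\|X\|_\rho=1$. By (3.2) and (4.1),
$$\varepsilon^2:=\|\sigma^{1/2}-\varphi\|_2^2\le\tfrac14\,t_*\operatorname{EP}(\sigma).$$
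The identity
$$\sigma-\varphi\varphi^*=(\sigma^{1/2}-\varphi)\,\sigma^{1/2}+\varphi\,(\sigma^{1/2}-\varphi)^*$$
gives $\|\sigma-\varphi\varphi^*\|_1\le2\varepsilon$. Because the $p_l$ commute with $\rho$, we have $\varphi\varphi^*=\sum_lY_lY_l^*\otimes p_l\rho$, and this operator is fixed by $\mathcal M$. Since $\mathcal M$ contracts the trace norm, $\|\sigma-\mathcal M(\sigma)\|_1\le4\varepsilon$. ∎

The lemma does not require $\sigma$ to be close to the Gibbs state. In particular, a metastable state with small entropy production is nearly unentangled with $R$, even if its Gibbs weight is exponentially small.

## 4.2. Lifetime bounds

Write $D(\sigma\|\sigma')=\operatorname{Tr}\sigma(\log\sigma-\log\sigma')$, and define
$$\Psi_t=\frac1t\int_0^t\Phi_{t-u}\circ\mathcal M\circ\Phi_u\,du.$$
This is an average of entanglement-breaking channels, so it is entanglement breaking.

**Theorem 4.2.1.** If (3.2) holds, then for all $t>0$ and all states $\sigma$ on $R\Lambda$,
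$$\|\Phi_t(\sigma)-\Psi_t(\sigma)\|_1\le2\sqrt{\frac{t_*}t\,D(\sigma\|\sigma_R\otimes\rho)}.$$
Moreover $D(\sigma\|\sigma_R\otimes\rho)\le2n(\log q+\beta J)$, and hence
$$\|\Phi_t-\Psi_t\|_\diamond\le\sqrt{8n(\log q+\beta J)\,t_*/t}.$$

*Proof.* In terms of the conditional entropy,
$$D(\sigma\|\sigma_R\otimes\rho)=-S(\Lambda|R)_\sigma+\beta\operatorname{Tr}(\sigma H)+\log\operatorname{Tr}e^{-\beta H}.$$
This is continuous in $\sigma$. It is at most $2n(\log q+\beta J)$, because $-S(\Lambda|R)\le n\log q$ and $\|H\|\le nJ$.

By continuity we may assume that $\sigma$ has full rank. Then $\sigma\ge c\,1_R\otimes\rho$ for some $c>0$, and $\sigma_u=\Phi_u(\sigma)$ obeys the same bound. The marginal $\sigma_R$ does not change in time.

The channels $e^{u\mathcal L'}$ fix $\sigma_R\otimes\rho$. By monotonicity of the relative entropy, $\mathcal L'$ makes a non-positive contribution to the derivative of $D(\sigma_u\|\sigma_R\otimes\rho)$. The contribution of $\mathcal L$ is $-\operatorname{EP}(\sigma_u)$. Thus
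$$\int_0^t\operatorname{EP}(\sigma_u)\,du\le D(\sigma\|\sigma_R\otimes\rho).$$
By Lemma 4.1.1 and the Cauchy–Schwarz inequality,
$$\|\Phi_t(\sigma)-\Psi_t(\sigma)\|_1\le\frac1t\int_0^t\|\sigma_u-\mathcal M(\sigma_u)\|_1\,du\le2\Big(\frac{t_*}t\int_0^t\operatorname{EP}(\sigma_u)\,du\Big)^{1/2}.\qquad∎$$

Let $\mathrm{Enc}$ be any channel from a $d$-level system to the spin system, and $\mathrm{Dec}$ any channel back. Both may depend on $t$. The entanglement fidelity is
$$F(t)=\langle\Omega|\,(\mathrm{Dec}\circ\Phi_t\circ\mathrm{Enc})(|\Omega\rangle\langle\Omega|)\,|\Omega\rangle,$$
where $\Omega$ is maximally entangled with a $d$-level reference.

We call the encoding *thermal* if $\mathrm{Enc}(1/d)=\rho$. This includes the encodings of [AHHH, BDL], which place the logical state in a tensor factor and leave the remaining factor in its Gibbs state.

**Corollary 4.2.2.** If (3.2) holds, and in particular for every two-dimensional commuting system, then
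$$F(t)\le\frac1d+\sqrt{\frac{t_*}t\Big(2\log d+D\big(\mathrm{Enc}(1/d)\,\|\,\rho\big)\Big)}.$$
If $d=2$ and $F(t)\ge3/4$, then
$$t\le23\,t_*\quad\text{for a thermal encoding},$$
$$t\le32\,n\,(\log q+\beta J)\,t_*\quad\text{for every encoding}.$$

*Proof.* Let $\sigma=\mathrm{Enc}(|\Omega\rangle\langle\Omega|)$ and $\delta=D(\sigma\|\sigma_R\otimes\rho)$. The state $\mathrm{Dec}\circ\Psi_t(\sigma)$ is separable, so its overlap with $\Omega$ is at most $1/d$. Theorem 4.2.1 then gives $F(t)\le1/d+\sqrt{t_*\delta/t}$.

We have $\delta=I(R:\Lambda)_\sigma+D(\sigma_\Lambda\|\rho)$, where $I(R:\Lambda)_\sigma\le2\log d$ and $\sigma_\Lambda=\mathrm{Enc}(1/d)$. This proves the first bound.

For $d=2$ and $F(t)\ge3/4$ we get $t\le16\,t_*\delta$. Insert $\delta\le2\log2$ for a thermal encoding, and $\delta\le2n(\log q+\beta J)$ in general. ∎

The corollary covers twisted quantum doubles and string-net models, with any boundaries, defects and bounded disorder that keep the terms commuting. It also covers commuting models in which topological order is coupled to a classical order parameter.

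## 4.3. Planar graphs and higher dimensions

Outside the Euclidean plane we replace Proposition 3.2.3 by plain bisection. Define the *dissection cost* $W(S)$ recursively. Put $W(S)=0$ if $|S|\le1$, and otherwise
$$W(S)=\min\Big\{J(S',S'')+\max\big(W(S'),W(S'')\big)\Big\},$$
where the minimum is over partitions of $S$ into two nonempty sets $S',S''$.

**Lemma 4.3.1.** Let $\Gamma_1,\Gamma_2$ be separated and $W=\max\big(W(\Gamma_1^c),W(\Gamma_2^c)\big)$. Then the system is classical beyond time $(4\kappa/\gamma_*)\,e^{2\beta(J+W)}$.

*Proof.* Induction with Lemma 3.1.2(2) gives $V_S\le e^{2\beta W(S)}\sum_{x\in S}V_{\{x\}}$. Lemma 3.1.2(3) gives $V_{\{x\}}\le\kappa e^{2\beta J}\mathcal D_x$. Now apply Proposition 3.3.1. ∎

For planar graphs we use Baker's layering [Bak] and two facts of Robertson and Seymour. Graph separators were used to bound code parameters in [BK].

- A planar graph of radius $s$ has tree-width at most $3s+1$ [RS3].
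- If a graph has tree-width at most $w$ and $S$ is a set of its vertices, one can delete at most $w+1$ vertices so that every remaining component contains at most $|S|/2$ vertices of $S$ [RS2].

**Theorem 4.3.2.** In each of the following cases, (3.2) holds with $t_*=(4\kappa/\gamma_*)\,e^{2\beta(J+W)}$, and so do Theorem 4.2.1 and Corollary 4.2.2.

1. The system is $D$-dimensional with density $\nu$, where $D\ge3$ and $\pi(\Lambda)\subset[0,L)^D$. Here
$$W=6\nu J(D-1)(2L)^{D-2}.$$
2. $\Lambda$ is the vertex set of a connected planar graph of degree at most $\Delta$, where $\Delta\ge2$, and every term has diameter at most $r\in\mathbb N$ in the graph metric. Here
$$W=(15r+2)\,\Delta^{r+1}J\,\log_{3/2}n.$$

*Proof.* Splitting a set into separated pieces costs nothing, so such pieces can be treated one at a time.

(1) Let $\Gamma_1$ and $\Gamma_2$ be the sets where $\pi_1\equiv0$ and $\pi_1\equiv2\bmod4$. They are separated, and their complements are unions of separated slabs of thickness three.

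Consider the part of a slab lying over a cube of side $2^j$ in the other $D-1$ coordinates. Then $D-1$ successive bisections reduce it to parts over cubes of side $2^{j-1}$. A term that crosses a cut contains a site in the layer next to the cut on a fixed side. So each bisection costs at most $3\nu J\,2^{j(D-2)}$. Summing over $j\le\lceil\log_2L\rceil$ gives the stated bound.

(2) Let $\ell(x)$ be the distance from $x$ to a fixed root, and call its level sets *layers*. Let $\Gamma_1$ and $\Gamma_2$ be the sets where $\lfloor\ell/r\rfloor\equiv0$ and $\lfloor\ell/r\rfloor\equiv2\bmod4$. They are separated, and their complements are unions of separated bands of at most $3r$ layers.

Fix a band, and let $G$ be the subgraph induced by it together with $r$ further layers on each side. Delete all later layers and contract all earlier layers, if there are any, to one vertex. The result is planar, has radius at most $5r$, and contains $G$. So $G$ has tree-width at most $15r+1$.

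Let $S$ be a subset of the band with $|S|\ge2$. Choose a set $U$ of at most $15r+2$ vertices such that each component of $G-U$ contains at most $|S|/2$ vertices of $S$. Partition $S$ according to these components, treating each vertex of $S\cap U$ as a class of its own. Every class has at most $|S|/2$ elements. The classes can therefore be grouped into two sets $S',S''$, each of size at most $2|S|/3$.

Suppose a term contains $x\in S'$ and $y\in S''$. A shortest path from $x$ to $y$ has length at most $r$, so it lies in $G$, and it must meet $U$. Thus $x$ is within distance $r$ of $U$. It follows that
$$J(S',S'')\le(15r+2)\,\Delta^{r+1}J.$$
Induction on $|S|$ gives $W(S)\le(15r+2)\Delta^{r+1}J\log_{3/2}|S|$. In both cases Lemma 4.3.1 completes the proof. ∎

At fixed temperature, the lifetime of a qubit is therefore at most polynomial in $n$ on any bounded-degree planar graph, including patches of hyperbolic tilings. In dimension $D\ge3$ it is at most $\exp O(L^{D-2})$, for every commuting Hamiltonian and every encoding. For stabilizer Hamiltonians with a thermal encoding, an upper bound was obtained by a different argument in [Yua, Appendix C].
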